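\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbf A}\newcommand{\PP}{\mathbf P}\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\F}{\mathbf F}
\newcommand{\sO}{\mathcal O}\newcommand{\sX}{\mathcal X}\newcommand{\sY}{\mathcal Y}
\newcommand{\sV}{\mathcal V}\newcommand{\sW}{\mathcal W}\newcommand{\sZ}{\mathcal Z}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem{questions}[prop]{Questions}

\title{Brauer group and Hasse principle for almost all fibres of a family}
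\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of rationally connected varieties over a number field, with any number of parameters, whose fibres in codimension~$1$ are split. For almost all values of the parameters, the Brauer--Manin obstruction to the Hasse principle is determined by the Brauer group of the generic fibre alone. For classes of bounded exponent, the same holds for all families of simply connected varieties, and for integral as well as rational points.
\end{abstract}

\maketitle

\section{Introduction}

Diagonal cubic surfaces over $\Q$ have long been known to behave in a somewhat paradoxical way. Almost all of them carry a nonconstant Brauer class, yet this class almost never obstructs the Hasse principle (Colliot-Th\'el\`ene, Kanevsky and Sansuc~\cite{CTKS}). Uematsu~\cite{Uem} showed that it cannot be given by one formula in the coefficients: the generic diagonal cubic surface has only constant Brauer classes. Similar phenomena have since been found in families of K3 surfaces (cf.~\cite{GLN}, \cite{San}). At the other extreme, the Ch\^atelet surfaces $y^2+z^2=(ax^2+b)(cx^2+d)$ carry a class which is given by a formula, and a positive proportion of them fail the Hasse principle (de la Bret\`eche and Browning~\cite{BB}).

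One is led to ask whether this is a general law. Given a family of varieties, are the classes that come from the generic fibre the only ones that matter for the Hasse principle, outside a set of parameters of density zero?

For a pencil of rationally connected varieties, Harari~\cite{Har94}, \cite{Har97} proved that the fibres outside a thin set have no other classes. With several parameters this fails, as Uematsu's example shows. The best general result of which we are aware is due to Bright~\cite{Bri18}. It concerns proper families whose fibres are geometrically integral in codimension~$1$ and have a reduced component in codimension~$2$. Under vanishing hypotheses on the cohomology of the total space, he shows that the algebraic Brauer group almost never gives an obstruction. His proof locates divisors of bad reduction by means of the residues of a class of degree~$3$, and exploits the variation of local invariants at the primes where the parameter meets these divisors. This variation is governed by torsors on the special fibre, as in the case of reduction to a cone treated in~\cite{CTKS} and \cite[\S4]{CTW}; see~\cite{Bri15} for the general case and~\cite{BBL} for applications to weak approximation.

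The aim of this article is to answer the question in the affirmative whenever the fibres in codimension~$1$ are split (Theorem~\ref{thm:main}). This is the usual condition under which a positive proportion of the fibres can be everywhere locally soluble (cf.~\cite{BBL}, \cite{LS}). We assume nothing about the cohomology of the total space or about the fibres in codimension~$2$. Transcendental classes are included, and the family need not be proper. The theorem applies to classes of any given exponent as soon as the geometric generic fibre has no nontrivial abelian \'etale covering; for rationally connected fibres it applies to the whole Brauer group. We use the ideas just recalled, together with the following observation. Even when a class $b$ has no generic formula, the difference $b(x)-b(x')$ always has one, on the fibre square of the family, and its ramification decides whether $b$ has one.

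Under Bright's condition in codimension~$2$, we deduce a quantitative form of Harari's fibration theorem over $\Q$: if one smooth fibre is unobstructed, so is a positive proportion of the fibres. We compute this proportion when the fibres in codimension~$1$ are reduced (Theorem~\ref{thm:density}). We do not prove that the proportion exists without these two further conditions. In fact, we show by an example that when the first one is dropped, solubility may be governed by a Jacobi symbol rather than by congruences.

Section~\ref{sec:field} introduces the difference classes and relates their residues to the obstruction in degree~$3$. In Section~\ref{sec:nf} we show that, over a number field, a class with unramified difference comes from the generic fibre. The main theorems are established in Section~\ref{sec:int}. Section~\ref{sec:rem} contains examples and the questions that remain.

\medskip
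\emph{Notation.} Cohomology is \'etale. An integer $m\geq1$ is fixed throughout, and $\Lambda=\bigcup_i\mu_{m^i}$. For a variety $Z$ over a field $F$, we write $\overline Z=Z\otimes_F\overline F$ and denote by $\Br(Z)/\Br(F)$ the cokernel of $\Br(F)\to\Br(Z)$. The group $\Br_m(Z)$ consists of the elements of $\Br(Z)$ whose image in this cokernel is killed by~$m$.

\section{Over a field of characteristic zero}\label{sec:field}

In this section we single out the classes that will turn out to come from the generic fibre (Proposition~\ref{prop:constant}). No arithmetic is involved.

Let $Z$ be a smooth, geometrically connected variety over a field $F$ of characteristic~$0$, with $H^1(\overline Z,\mu_m)=0$. Then $H^1(\overline Z,\Lambda)=0$, so that $H^2(\overline Z,\mu_m)$ is the $m$-torsion subgroup of $H^2(\overline Z,\Lambda)$. For $M=\mu_m$ or $M=\Lambda$, the Hochschild--Serre spectral sequence gives an exact sequence
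\begin{equation}\label{eq:HS}
0\to H^2(F,M)\to H^2(Z,M)\to H^2(\overline Z,M)^{\Gal(\overline F/F)}\xrightarrow{\ c\ }H^3(F,M).
\end{equation}
By the K\"unneth formula, all this also applies to $Z\times Z$. Let $p_1,p_2$ be its two projections.

\begin{lem}\label{lem:delta}
For every Galois-invariant $\beta\in H^2(\overline Z,M)$, there is a unique $\delta(\beta)\in H^2(Z\times Z,M)$ which vanishes on the diagonal and whose image over $\overline F$ is $p_1^*\beta-p_2^*\beta$.
\end{lem}

\begin{proof}
By functoriality, $c(p_1^*\beta)=c(\beta)=c(p_2^*\beta)$. Hence $p_1^*\beta-p_2^*\beta$ lifts to $H^2(Z\times Z,M)$, uniquely up to $H^2(F,M)$. The restriction of a lift to the diagonal vanishes over $\overline F$, so it comes from a unique element of $H^2(F,M)$. We subtract that element.
\end{proof}

By uniqueness, $\delta$ is additive and is compatible with extensions of $F$ and with the inclusion $\mu_m\subset\Lambda$. If $\beta$ is the image of $b\in H^2(Z,M)$, then $\delta(\beta)=p_1^*b-p_2^*b$.

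Now let $k$ be a field of characteristic~$0$, let $X$ be a smooth integral variety over $k$ and let $f:X\to\A^n_k$ be a dominant morphism. Write $K=k(t_1,\dots,t_n)$. Let $X_K$ be the generic fibre and let $X^\circ\subset X$ be the open set where $f$ is smooth; it contains $X_K$. We always assume:
\begin{itemize}
\item[(H)] $X_{\overline K}$ is connected and $H^1(X_{\overline K},\Q/\Z)=0$.
\end{itemize}
We shall consider two conditions on the degenerate fibres:
\begin{itemize}
\item[(S1)] the fibre of $X^\circ$ above every point of codimension~$1$ of $\A^n_k$ has a geometrically integral connected component;
\item[(S2)] the fibre of $X^\circ$ above every point of codimension~$2$ is nonempty.
\end{itemize}
The first says that the fibres of $f$ in codimension~$1$ are split in the sense of~\cite{Sko96}.

The variety $X^{(2)}=X^\circ\times_{\A^n_k}X^\circ$ is smooth over $\A^n_k$ and integral, with generic fibre $X_K\times X_K$. Consider the finite group
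\[
B=H^2(X_{\overline K},\mu_m)^{\Gal(\overline K/K)}.
\]
Let $B_0\subset B$ be the subgroup of those $\beta$ for which $\delta(\beta)$ has zero residue at every point of codimension~$1$ of $X^{(2)}$.

We shall use the following facts about residues (cf.~\cite[Remark~1.11, Propositions~4.6 and~8.6]{Ros}). For a smooth integral $k$-variety $V$ they form a complex
\begin{equation}\label{eq:gersten}
H^i(k(V),M)\xrightarrow{\partial}\bigoplus_{\operatorname{codim}x=1}H^{i-1}(k(x),M(-1))\xrightarrow{\partial}\bigoplus_{\operatorname{codim}x=2}H^{i-2}(k(x),M(-2)),
\end{equation}
which is compatible with smooth pull-back. For $V=\A^n_k$, this complex is exact in the middle and the kernel of its first map is $H^i(k,M)$.

\begin{prop}\label{prop:constant}
Assume \textup{(S1)}. If $\beta\in B_0$, then $c(\beta)\in H^3(K,\mu_m)$ comes from $H^3(k,\mu_m)$.
\end{prop}

\begin{proof}
It suffices to show that $c(\beta)$ has zero residue at every point of codimension~$1$ of $\A^n_k$. Let $R$ be the henselization of the local ring at such a point, $\kappa$ its residue field and $R'$ its strict henselization. Let $F\subset F'$ be the fraction fields of $R$ and $R'$. Choose a geometrically integral component $W$ of $X^\circ_\kappa$ and remove the other components from $X^\circ\otimes R$. We obtain a smooth morphism $h:\sY\to\Spec(R)$ with generic fibre $X_F$ and special fibre~$W$. Put $\sY'=\sY\otimes_RR'$.

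By (H), the group $H^1(X_{F'},\mu_m)$ is equal to $F'^*/F'^{*m}$, which is cyclic of order $m$ and generated by a uniformizer. The residue map $H^1(X_{F'},\mu_m)\to H^0(\overline W,\Z/m)$ is therefore bijective. The Gysin sequence then shows that $H^1(\sY',\mu_m)=0$ and that the sequence
\begin{equation}\label{eq:gysin}
0\to H^2(\sY',\mu_m)\to H^2(X_{F'},\mu_m)\to H^1(\overline W,\Z/m)
\end{equation}
is exact.

As $F'$ has cohomological dimension~$1$, the sequence~\eqref{eq:HS} shows that $\beta$ lifts to a unique class $\beta'\in H^2(X_{F'},\mu_m)$. This class is invariant under $\Gal(F'/F)=\Gal(\overline\kappa/\kappa)$. Let $\rho\in H^1(\overline W,\Z/m)$ be its residue. Over $F'$ we have $\delta(\beta)=p_1^*\beta'-p_2^*\beta'$, whose residue along $\overline W\times\overline W$ is $p_1^*\rho-p_2^*\rho$. This residue vanishes since $\beta\in B_0$. Restricting to $\overline W\times\{w\}$ for some $w\in W(\overline\kappa)$, we find that $\rho=0$. By~\eqref{eq:gysin}, the class $\beta'$ extends to a Galois-invariant element of $H^2(\sY',\mu_m)$.

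The stalks of $R^qh_*\mu_m$ are $H^q(\sY',\mu_m)$ and $H^q(X_{\overline F},\mu_m)$. We have thus shown that $h_*\mu_m=\mu_m$, that $R^1h_*\mu_m=0$ and, $R$ being henselian, that $\beta$ extends to a global section of $R^2h_*\mu_m$. The Leray spectral sequence of $h$ provides a differential
\[
H^0(R,R^2h_*\mu_m)\to H^3(R,\mu_m)
\]
which restricts to $c$ over $F$. Hence the image of $c(\beta)$ in $H^3(F,\mu_m)$ comes from $H^3(R,\mu_m)$, and its residue is zero.
\end{proof}

\section{Over a number field}\label{sec:nf}

We keep the above notation and assume from now on that $k$ is a number field. Then $H^3(k,\Lambda)=0$: this group is a direct summand of $H^3(k,\mathbf G_{\mathrm m})$, which vanishes by class field theory.

By Deligne's generic base change theorem \cite[Th.~1.9]{Del}, there is a dense open set $U\subset\A^n_k$ above which $f$ is smooth and the sheaves $R^qf_*\mu_m$, for $q\leq2$, are locally constant and compatible with base change. Thus $B=H^0(U,R^2f_*\mu_m)$, and \eqref{eq:HS} applies to the fibre $X_t$ for all $t\in U(k)$. For $\beta\in B$, the value of $\beta$ at $t$ lifts to $H^2(X_t,\Lambda)$, uniquely up to $H^2(k,\Lambda)$. It therefore defines an element
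\[
\beta_t\in\Br_m(X_t)/\Br(k).
\]

We shrink $U$ so that $\delta$ extends to a homomorphism $B\to H^2(X^{(2)}_U,\mu_m)$ and the two properties in Lemma~\ref{lem:delta} hold above $U$, the second as an equality of sections of the second direct image of $\mu_m$. These properties pass to the fibres. By the uniqueness in that lemma, for $t\in U(k)$, a place $v$ and $x,x'\in X_t(k_v)$, we have
\begin{equation}\label{eq:diff}
\inv_v\beta_t(x)-\inv_v\beta_t(x')=\inv_v\delta(\beta)(x,x').
\end{equation}
The left-hand side does not depend on the representative chosen for $\beta_t$.

The next lemma is a variant of Harari's specialization argument~\cite{Har97}.

\begin{lem}\label{lem:spec}
For $t\in U(k)$ outside a thin set, the homomorphism $B\to\Br_m(X_t)/\Br(k)$, $\beta\mapsto\beta_t$, is surjective.
\end{lem}

\begin{proof}
Outside a thin set, the Galois group of $k$ and the group $\pi_1(U)$ have the same image in the automorphism group of $H^2(\overline{X_t},\mu_m)$. For such $t$, the invariants of this module are the values at $t$ of the elements of $B$.

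An element of $\Br_m(X_t)/\Br(k)$ has a representative killed by a power of $m$, which lifts to some $b\in H^2(X_t,\Lambda)$. By the Kummer sequence, the kernel of $H^2(X_t,\Lambda)\to\Br(X_t)$ is the divisible group $\Pic(X_t)\otimes\Z[1/m]/\Z$. The class $mb$ lies in the sum of this kernel and of $H^2(k,\Lambda)$. After modifying $b$ by an element of the kernel, we may assume that $mb\in H^2(k,\Lambda)$. The image of $b$ over $\overline k$ is then an invariant element of $H^2(\overline{X_t},\mu_m)$.
\end{proof}

\begin{prop}\label{prop:generic}
Assume \textup{(S1)} and let $\beta\in B_0$.

\textup{(a)} There is an element of $\Br(X_K)$ which specializes to $\beta_t$ at every rational point $t$ of a dense open subset of $U$.

\textup{(b)} If \textup{(S2)} also holds, this element can be chosen in $\Br(X^\circ)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:constant} and the vanishing of $H^3(k,\Lambda)$, the image of $c(\beta)$ in $H^3(K,\Lambda)$ is zero. Hence $\beta$ lifts to a class $b\in H^2(X_K,\Lambda)$. This class spreads out to a lift of $\beta$ above a dense open subset of $U$, which proves~(a).

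Let $D$ be a point of codimension~$1$ of $\A^n_k$, with residue field $\kappa$. For each connected component $W'$ of $X^\circ_\kappa$, let $r_{W'}\in H^1(W',\Lambda(-1))$ be the residue of $b$. Let $W$ be a geometrically integral component. Since $\delta(\beta)=p_1^*b-p_2^*b$ is unramified on $X^{(2)}$, we have
\begin{equation}\label{eq:res}
p_1^*r_W=p_2^*r_{W'}\quad\text{on }W\times_\kappa W'.
\end{equation}
Restricting to the fibre of $p_2$ above a geometric point, we see that $r_W$ vanishes on $\overline W$. It therefore comes from a unique $r_D\in H^1(\kappa,\Lambda(-1))$. As $W$ is geometrically integral, $p_2^*$ is injective on $H^1$. So \eqref{eq:res} shows that every $r_{W'}$ is the image of $r_D$.

Only finitely many $r_D$ are nonzero. In the complex~\eqref{eq:gersten} for $X^\circ$, the family $r=(r_D)$ satisfies $f^*r=\partial b$, whence $f^*\partial r=\partial\partial b=0$. Under (S2), the map $f^*$ is injective on the third term of the complex, whose summands are groups $H^0$. Thus $\partial r=0$, and $r=\partial a$ for some $a\in H^2(K,\Lambda)$. The class $b-f^*a$ has no residue on $X^\circ$. By purity it defines an element of $\Br(X^\circ)$, which proves~(b).
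\end{proof}

\begin{rmk}\label{rmk:cone}
Let $\pi:Y\to\PP^n_k$ be a dominant morphism, with $Y$ smooth and integral and $n\geq1$, which satisfies the analogues of (H), (S1) and (S2). Let $X$ be the total space of the line bundle $\pi^*\sO(-1)$ and let $f:X\to\A^{n+1}_k$ be the natural map. Away from the origin, $f$ is a base change of $\pi$. Hence $f$ satisfies (H) and (S1), and also (S2) if $n\geq2$.

If $n=1$, condition (S2) fails at the origin, but the conclusion of Proposition~\ref{prop:generic}~(b) still holds. Indeed, $K$ is purely transcendental over $K_0=k(\PP^1)$, so that $\beta$ is invariant under $\Gal(\overline{K_0}/K_0)$ and $H^3(K_0,\Lambda)\to H^3(K,\Lambda)$ is injective. We may therefore take $b$ in $H^2(Y_{K_0},\Lambda)$. Then $r_D=0$ unless $D$ lies above a closed point $P\in\PP^1_k$. In that case $r_W$ is geometrically trivial and comes from a geometrically integral component of the smooth locus of $Y_P$, so that $r_D$ comes from $H^1(k(P),\Lambda(-1))$. It follows that $\partial r=0$.
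\end{rmk}

\section{Over the integers}\label{sec:int}

Let $\sO$ be the ring of integers of $k$. For a place $v$, let $\sO_v$ be its completion, with $\sO_v=k_v$ if $v$ is archimedean. For finite $v$, let $\F_v$ be the residue field and $q_v$ its cardinality. A property holds for \emph{almost all} $t\in\sO^n$ if the proportion of exceptions in the ball of radius $T$ of $\sO^n\otimes\R$ tends to $0$ as $T\to\infty$.

Let $\sX\to\A^n_{\sO}$ be a separated morphism of finite type such that $X=\sX\otimes k$ is smooth and integral. For $t\in\sO^n$, set $\sX_t(\A)=\prod_v\sX_t(\sO_v)$. If the morphism is proper, this is the full set of adelic points of $X_t$. For $C\subset\Br(X_t)$, we denote by $\sX_t(\A)^C$ the subset orthogonal to $C$ under the Brauer--Manin pairing. We can now prove our main result.

\begin{thm}\label{thm:main}
Assume \textup{(H)} and \textup{(S1)}, and let $m\geq1$. There is a finite set $G\subset\Br(X_K)$ whose specialization $G_t\subset\Br_m(X_t)$ has the following properties for almost all $t\in\sO^n$.

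\textup{(a)} The set $\sX_t(\A)^{\Br_m(X_t)}$ is nonempty if and only if $\sX_t(\A)^{G_t}$ is nonempty.

\textup{(b)} If $\sX_t(\A)\neq\varnothing$, every element of $\Br_m(X_t)$ outside $G_t+\Br(k)$ defines a nonconstant function on $\sX_t(\A)$, and so obstructs approximation.

If moreover \textup{(S2)} holds, one can take $G\subset\Br(X^\circ)$.
\end{thm}

In particular, if $\Br(K)\to\Br(X_K)$ is surjective, then $\Br_m(X_t)$ almost never obstructs the Hasse principle.

\begin{rmk}\label{rmk:rc}
Suppose that $X_K$ is projective and rationally connected. Then (H) holds. Moreover, for $t$ in a dense open set, $\Br(\overline{X_t})$ is finite of constant order and $\Pic(\overline{X_t})$ is free of constant rank $r$ (cf.~\cite{CTS}). The group $H^1(k,\Pic(\overline{X_t}))$ is killed by the order of a finite subgroup of $\mathrm{GL}_r(\Z)$, and such orders are bounded. Hence one can choose $m$ so that $\Br_m(X_t)=\Br(X_t)$ for all these $t$, and the theorem describes the whole Brauer--Manin obstruction. The same reasoning shows that $\Br(X_K)/\Br(K)$ is finite.
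\end{rmk}

Put $\widehat B=\Hom(B,\Q/\Z)$ and let $\Gamma\subset\widehat B$ be the annihilator of $B_0$. For $t\in\sO^n\cap U(k)$, define $e_t:\sX_t(\A)\to\widehat B$ by
\[
e_t\bigl((x_v)\bigr)(\beta)=\sum_v\inv_v\beta_t(x_v),
\]
and let $E_t$ be the image of $e_t$. The theorem will follow from the next proposition, which does not require (S1).

\begin{prop}\label{prop:stable}
For almost all $t\in\sO^n$, the set $E_t$ is stable under translation by $\Gamma$.
\end{prop}

\begin{proof}
The classes $\delta(\beta)$ can ramify only along the finitely many prime divisors $W$ of $X^{(2)}$ which do not meet $X_U^{(2)}$. Identify $\Z/m$ with $\frac1m\Z/\Z$. For each such $W$, the residues of the $\delta(\beta)$ give a homomorphism $B\to H^1(k(W),\Z/m)$, that is, a homomorphism $\rho_W$ from the absolute Galois group of $k(W)$ to $\widehat B$. By the definition of $B_0$ and by duality, the images of the $\rho_W$ generate $\Gamma$. We may therefore fix $W$ and an element $g$ of the image of $\rho_W$. It suffices to prove that $E_t+g\subset E_t$ for almost all~$t$.

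Since $X^{(2)}$ is smooth over $\A^n_k$, the divisor $W$ dominates a hypersurface. Let $\Phi\in\sO[t_1,\dots,t_n]$ be an equation of this hypersurface, irreducible over $k$. We spread out a small neighbourhood of the generic point of $W$. This gives a finite set $S$ of places, containing the archimedean places and those dividing $m$, and an open subscheme $\sV$ of $\sX\times_{\A^n_\sO}\sX$ such that:
\begin{itemize}
\item $\sV$ is smooth over $\A^n_{\sO_S}$;
\item the closed subscheme $\sW\subset\sV$ defined by $\Phi=0$ is integral and smooth over $\sO_S$, with the same generic point as $W$;
\item the classes $\delta(\beta)$ extend to $H^2(\sV\setminus\sW,\mu_m)$.
\end{itemize}
By purity their residues lie in $H^1(\sW,\Z/m)$, so $\rho_W$ factors through $\pi_1(\sW)$. For a closed point $w\in\sW$, we write $\Fr_w$ for its Frobenius element.

\begin{lem}\label{lem:local}
Let $v\notin S$ and $t\in\sO^n\cap U(k)$ be such that $v(\Phi(t))=1$. Let $w\in\sW(\F_v)$ lie above the reduction of $t$. There exist $x,x'\in\sX_t(\sO_v)$ such that
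\[
\inv_v\beta_t(x)-\inv_v\beta_t(x')=\rho_W(\Fr_w)(\beta)\quad\text{for all }\beta\in B.
\]
\end{lem}

\begin{proof}
By smoothness and Hensel's lemma, $w$ lifts to a point $(x,x')\in\sV(\sO_v)$ above $t$. As $\Phi(t)$ is a uniformizer, the inverse image of $\sW$ in $\Spec(\sO_v)$ is the reduced closed point. By functoriality of the Gysin sequence, the residue of $\delta(\beta)(x,x')\in H^2(k_v,\mu_m)$ is the value at $w$ of the residue of $\delta(\beta)$ along $\sW$ (cf.~\cite[\S2.4]{Har94}, \cite[\S4]{CTW}). The local invariant of a class is the value of its residue on the Frobenius element, so the lemma follows from~\eqref{eq:diff}. The opposite sign convention for residues would only exchange $x$ and $x'$.
\end{proof}

For $v\notin S$, let $\Sigma_v\subset\F_v^n$ be the image of the set of $w\in\sW(\F_v)$ with $\rho_W(\Fr_w)=g$. We say that $v$ is \emph{useful} for $t\in\sO^n$ if $t$ reduces into $\Sigma_v$ and $v(\Phi(t))=1$.

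\begin{lem}\label{lem:many}
For every $N\geq1$, almost all $t\in\sO^n$ have at least $N$ useful places.
\end{lem}

\begin{proof}
Let $d$ be the dimension of the scheme $\sW$. By Chebotarev's theorem for schemes of finite type over $\Z$ \cite[Theorem~7]{Ser65}, the closed points $w\in\sW$ with $\rho_W(\Fr_w)=g$ have positive Dirichlet density. Hence the sum of $|\kappa(w)|^{-d}$ over these points diverges.

The fibre of $\sW$ above $v$ has $O(q_v^{j(d-1)})$ points over the extension of $\F_v$ of degree $j$, uniformly in $v$ and $j$. The points of degree $j\geq2$ thus contribute $O(\sum_v\sum_{j\geq2}q_v^{-j})$ to our sum, which is finite. On the other hand, the nonempty fibres of $\sW\to\A^n_{\sO_S}$ have dimension $d-n$, so each point of $\Sigma_v$ has $O(q_v^{d-n})$ preimages in $\sW(\F_v)$. We conclude that
\[
\sum_{v\notin S}|\Sigma_v|\,q_v^{-n}=\infty.
\]

The hypersurface $\Phi=0$ is smooth over $\sO_S$ at the points of $\Sigma_v$, since $\sW$ is smooth over both of these schemes. The condition that $v$ be useful for $t$ is therefore a congruence condition modulo the square of the prime $v$, of density $\lambda_v=|\Sigma_v|\,q_v^{-n}(1-q_v^{-1})$. By the Chinese remainder theorem, these conditions are independent for $v$ in any finite set $S'$ disjoint from $S$. The number of useful places in $S'$ then has mean $\lambda=\sum_{v\in S'}\lambda_v$ and variance at most $\lambda$. If $\lambda\geq2N$, Chebyshev's inequality shows that the $t$ with fewer than $N$ useful places have upper density at most $4/\lambda$. As $\lambda$ can be made arbitrarily large, the lemma is proved.
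\end{proof}

We return to the proposition. Let $t\in\sO^n\cap U(k)$ have at least $m|B|$ useful places. At each of them, choose $x_v,x'_v\in\sX_t(\sO_v)$ by Lemma~\ref{lem:local}, in such a way that replacing $x'_v$ by $x_v$ adds $g$ to the value of $e_t$.

Let $z\in\sX_t(\A)$. For each useful $v$, replacing $z_v$ by $x'_v$ adds some element $h_v\in\widehat B$ to $e_t(z)$. We have no control over $h_v$, as $z_v$ may reduce to any component of the special fibre. However, there are $m$ useful places at which the $h_v$ are all equal. Since $\widehat B$ is killed by $m$, replacing $z_v$ by $x'_v$ at these $m$ places does not change $e_t(z)$. If we then replace $x'_v$ by $x_v$ at one of them, we obtain a point of $\sX_t(\A)$ whose image is $e_t(z)+g$. By Lemma~\ref{lem:many}, this applies to almost all $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $\beta\in B_0$, choose an element of $\Br(X_K)$ as in Proposition~\ref{prop:generic}, lying in $\Br(X^\circ)$ if (S2) holds. Let $G$ be the set of these elements. A thin set meets $\sO^n$ in a set of density zero, by a theorem of Cohen (cf.~\cite[\S13.1]{Ser97}). Hence, for almost all $t$, the conclusions of Lemma~\ref{lem:spec} and Proposition~\ref{prop:stable} hold, and $G_t$ represents the classes $\beta_t$ with $\beta\in B_0$.

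For such $t$, the set $\sX_t(\A)^{\Br_m(X_t)}$ is nonempty if and only if $0\in E_t$, while $\sX_t(\A)^{G_t}$ is nonempty if and only if $E_t$ meets $\Gamma$. These conditions are equivalent because $E_t+\Gamma=E_t$. This proves~(a).

An element of $\Br_m(X_t)$ outside $G_t+\Br(k)$ represents $\beta_t$ for some $\beta\notin B_0$. There is $g\in\Gamma$ with $g(\beta)\neq0$. For $e\in E_t$, the elements $e$ and $e+g$ of $E_t$ take different values on $\beta$, which proves~(b).
\end{proof}

We now take $k=\Q$ and count the unobstructed fibres. Let $Y$ be a smooth projective integral variety and let $\pi:Y\to\PP^n_\Q$, $n\geq1$, be a dominant morphism with rationally connected generic fibre. Let $f:X\to\A^{n+1}_\Q$ be the proper morphism attached to $\pi$ in Remark~\ref{rmk:cone}. Denote by $\mu$ the natural probability measure on $[-1,1]^{n+1}\times\prod_p\Z_p^{n+1}$, and by $\Omega$ the set of elements of this product which lift to an adelic point of $X^\circ$ orthogonal to $\Br(X^\circ)$. Finally, let $\mathcal P\subset\PP^n(\Q)$ be the set of points whose fibre under $\pi$ is smooth and has a nonempty Brauer--Manin set. Densities in $\PP^n(\Q)$ refer to the usual height.

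\begin{thm}\label{thm:density}
Assume that $\pi$ satisfies \textup{(S1)} and \textup{(S2)}.

\textup{(a)} The set $\Omega$ is measurable, and the lower density of $\mathcal P$ is at least $\mu(\Omega)$. If $\mathcal P\neq\varnothing$, then $\mu(\Omega)>0$.

\textup{(b)} If the fibres of $\pi$ in codimension~$1$ are reduced, then $\mathcal P$ has density $\mu(\Omega)$.
\end{thm}

\begin{proof}
By M\"obius inversion, a bound of the required kind follows from the corresponding count of vectors; we make this precise at the end of the proof. Choose a proper model $\sX\to\A^{n+1}_\Z$ of $f$, and let $\sX^\circ$ be its smooth locus. In this proof, $U$ denotes the largest open subset of $\A_\Q^{n+1}$ above which $f$ is smooth. It is stable under scaling.

If the pull-back of $a\in\Br(K)$ lies in $\Br(X^\circ)$, then (S1) forces all residues of $a$ on $\A^{n+1}_\Q$ to vanish, so that $a\in\Br(\Q)$. Thus $\Br(X^\circ)/\Br(\Q)$ embeds into $\Br(X_K)/\Br(K)$, which is finite. Let $G\subset\Br(X^\circ)$ be a finite set of representatives. By Theorem~\ref{thm:main} and Remarks~\ref{rmk:cone} and~\ref{rmk:rc}, for almost all $t\in\Z^{n+1}$, the point $[t]$ belongs to $\mathcal P$ if and only if $\sX_t(\A)^G\neq\varnothing$.

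The generic fibre of $f$, and the geometrically integral components provided by (S1), spread out to families of geometrically integral varieties. By the Lang--Weil estimates and Hensel's lemma, there are an integer $P_0$ and a closed subscheme $\sZ\subset\A^{n+1}_\Z$, with $\sZ_\Q$ of codimension at least~$2$, such that:
\begin{itemize}
\item[($*$)] if $p>P_0$ and $t\in\Z_p^{n+1}$ does not reduce into $\sZ$, then $t$ lifts to $\sX^\circ(\Z_p)$.
\end{itemize}
After increasing $P_0$, we may assume that $G$ vanishes on $\sX^\circ(\Z_p)$ for all $p>P_0$.

Under the hypothesis of (b), we can enlarge $\sZ$ so that the complement of $X^\circ$ has codimension at least~$2$ in $X\setminus f^{-1}(\sZ_\Q)$. By purity, $G$ extends to this smooth variety, and then to its model outside finitely many primes. As the model is proper over $\A^{n+1}_\Z\setminus\sZ$, we may assume in this case that:
\begin{itemize}
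\item[($**$)] for $p$ and $t$ as in ($*$), the classes in $G$ vanish on all of $X_t(\Q_p)$.
\end{itemize}

For $P\geq P_0$, let $S_P$ consist of $\infty$ and the primes $p\leq P$. We say that a family $(t_v)$ is \emph{$P$-admissible} if $t_v\in U(\Q_v)$ for $v\in S_P$ and if there are points $x_v\in X_{t_v}(\Q_v)$ such that $\sum_{v\in S_P}\inv_vb(x_v)=0$ for all $b\in G$. We say that it is \emph{$P$-exceptional} if $t_p$ reduces into $\sZ$ for some $p>P$. Let $\Omega_P$ be the set of $P$-admissible elements of $[-1,1]^{n+1}\times\prod_p\Z_p^{n+1}$.

Above $U$ the morphism $f$ is smooth and proper, and local invariants are locally constant. Hence $P$-admissibility is an open and closed condition on $\prod_{v\in S_P}U(\Q_v)$. In particular, the boundary of $\Omega_P$ has measure zero, and the condition is unaffected by multiplying $t_\infty$ by a positive real number. It follows that the $P$-admissible vectors $t\in\Z^{n+1}$ have density $\mu(\Omega_P)$.

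The $P$-exceptional families have measure $O(\sum_{p>P}p^{-2})$. By ($*$), an element of $\Omega_P$ which is not $P$-exceptional lies in $\Omega$. Conversely, an element of $\Omega$ whose components lie in $U$ belongs to $\Omega_P$ for all large $P$. So the indicator function of $\Omega_P$ converges almost everywhere to that of $\Omega$. Thus $\Omega$ is measurable and $\mu(\Omega_P)\to\mu(\Omega)$.

By Ekedahl's sieve~\cite{Eke}, the upper density of the $P$-exceptional vectors $t\in\Z^{n+1}$ tends to $0$ as $P\to\infty$. For any other vector $t\in U(\Q)$, $P$-admissibility implies $\sX_t(\A)^G\neq\varnothing$ by ($*$), and the converse holds if ($**$) does. Hence the vectors $t$ with $[t]\in\mathcal P$ have lower density at least $\mu(\Omega)$, and density exactly $\mu(\Omega)$ in case~(b).

To pass to $\PP^n(\Q)$, apply the same argument to primitive vectors, including the origin in $\sZ$. This replaces $\Omega$ by its subset $\Omega'$ of families which are primitive at every $p$, and gives the proportion $\zeta(n+1)\mu(\Omega')$ in $\PP^n(\Q)$. The condition defining $\Omega$ is invariant under scaling by $\Q^*$. Indeed, for $\lambda\in\Q^*$ and $b\in\Br(X^\circ)$, the class $\lambda^*b$ again lies in $\Br(X^\circ)$. It is also invariant under positive scaling of $t_\infty$. For almost every family, the finite part is uniquely the product of an integer $j\geq1$ and a primitive family. Therefore $\mu(\Omega)=\sum_jj^{-n-1}\mu(\Omega')=\zeta(n+1)\mu(\Omega')$, as required.

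Finally, suppose that $\mathcal P\neq\varnothing$. Then $X^\circ$ has an adelic point $(x_v)$ orthogonal to $G$ above an integral vector. Rescaling $x_\infty$ by a positive real number, we may assume that $f(x_\infty)$ is interior to $[-1,1]^{n+1}$. Choose $P$ so large that $G$ vanishes at $x_p$ and $\sZ(\F_p)\neq\F_p^{n+1}$ for $p>P$. By the implicit function theorem and ($*$), the set $\Omega$ contains all families which are close enough to $(f(x_v))$ at the places of $S_P$ and are not $P$-exceptional. These form a set of positive measure.
\end{proof}

When the Brauer--Manin obstruction to the Hasse principle is the only one for the smooth fibres, $\mathcal P$ is the set of smooth fibres with a rational point. Colliot-Th\'el\`ene conjectures that this is always so. It is known, for instance, for Ch\^atelet surfaces~\cite{CTSSD} and for smooth compactifications of homogeneous spaces of connected linear groups with connected stabilizers~\cite{Bor}.

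\section{Remarks, examples and questions}\label{sec:rem}

\subsection{Families with no obstruction}

Suppose that (H), (S1) and (S2) hold and that $\Br(X^\circ)=\Br(k)$. Theorem~\ref{thm:main} then shows that $\Br_m(X_t)$ almost never obstructs the Hasse principle. No knowledge of the groups $\Br(X_t)$ is needed.

\begin{example}
Let $P_1,\dots,P_n$ be linearly independent forms of the same degree in four variables, with no common zero. Let $X\subset\A^n_k\times\PP^3_k$ be defined by $\sum t_iP_i=0$. Suppose that the fibres in codimension~$1$ are geometrically integral and that those in codimension~$2$ have a smooth point. The variety $X$ is a vector bundle over $\PP^3_k$, and $X\setminus X^\circ$ has codimension at least~$2$. Hence $\Br(X^\circ)=\Br(k)$. For every $m$, the classes of exponent $m$, algebraic or transcendental, almost never obstruct the Hasse principle on these surfaces. For algebraic classes, compare~\cite{Bri18}.
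\end{example}

\begin{example}
Consider the affine surfaces $C(x,y,z)=a$, the parameters being $a$ and the ten coefficients of the cubic form $C$. Here $X\simeq\A^{13}_k$, the complement of $X^\circ$ has codimension~$3$, and (S1) and (S2) hold. So does (H), since a smooth cubic surface is simply connected and its hyperplane class is primitive. By Bright and Lyczak~\cite{BL}, the order of $\Br(X_t)/\Br(k)$ is bounded when $a\neq0$ and $C$ is nonsingular. Thus, for almost all $(C,a)$ over any number field, the full Brauer group gives no obstruction to the integral Hasse principle.
\end{example}

\subsection{An obstruction given by a Jacobi symbol}

Without (S2), the element $\partial r$ in the proof of Proposition~\ref{prop:generic} need not vanish. The following variant of Iskovskikh's surface shows the effect on rational points.

\begin{prop}\label{prop:jacobi}
Let $a,b$ be coprime positive integers with $a\equiv1\bmod 24$ and $a\neq b^2$. The Ch\^atelet surface with affine equation
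\begin{equation}\label{eq:chatelet}
y^2-az^2=(x^2+b)(bx^2+a)
\end{equation}
has points over all completions of $\Q$. It has a rational point if and only if the Jacobi symbol $\left(\frac ba\right)$ is equal to $1$; otherwise there is a Brauer--Manin obstruction.
\end{prop}

\begin{proof}
We may assume that $a$ is not a square. Put $F_1=x^2+b$ and $F_2=bx^2+a$. These polynomials are coprime and remain irreducible over $\Q(\sqrt a)$. The Brauer group of the surface is therefore generated, modulo constants, by the quaternion algebra $(a,F_1)=(a,F_2)$, and the Brauer--Manin obstruction is the only one (cf.~\cite{CTSSD}, \cite[\S7.1]{Sko01}). It suffices to find local points and to compute the Hilbert symbol $(a,F_1(x))_v$ at the local points where $F_1F_2\neq0$.

If $a$ is a square in $\Q_v$, as it is for $v\in\{\infty,2,3\}$, local points exist and the symbol is $1$.

Let $p\nmid a$ be an odd prime such that $a$ is not a square modulo $p$. The norms from $\Q_p(\sqrt a)$ are the elements of even valuation. We obtain a point by taking $x=0$ if $p\nmid b$, and $x=1$ if $p\mid b$. Suppose that $F_1(x)$ had odd valuation at some point. Then so would $F_2(x)$, and $x$ would be integral. Both values would be divisible by $p$, which gives $a\equiv b^2\bmod p$, a contradiction. So the symbol is $1$.

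Let $p\mid a$, so that $p\geq5$ and $p\nmid b$. If $v_p(x)>0$, then $F_1(x)\in b\,\Q_p^{*2}$. If $v_p(x)\leq0$, then $F_2(x)\in b\,\Q_p^{*2}$. In both cases the symbol is $(a,b)_p=\bigl(\frac bp\bigr)^{v_p(a)}$. If $b$ is a square modulo $p$, there is a point with $x=1/p$ and $z=0$. Otherwise the affine conic $u^2=b(x^2+b)$ has $p+1$ points over $\F_p$, of which at most $4$ satisfy $xu=0$. Any other point gives a value of $x$ for which $F_1F_2$ is a nonzero square modulo $p$.

The product of the local symbols is thus $\left(\frac ba\right)$ at every adelic point.
\end{proof}

Let $X\to\A^2_\Q$ be a proper morphism, with $X$ smooth and integral, which extends the family of these Ch\^atelet surfaces above $ab(a-b^2)\neq0$. Above every point of codimension~$1$, the equation~\eqref{eq:chatelet} defines a geometrically integral variety. Since splitness does not depend on the regular proper model~\cite{Sko96}, condition (S1) holds, and assertions (a) and (b) of Theorem~\ref{thm:main} apply.

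However, $G$ cannot be chosen in $\Br(X^\circ)$. Suppose that it could, with $m$ as in Remark~\ref{rmk:rc}. The fibre above $(25,6)$ has a rational point. The real region defined by $b>0$ and $0<a<b^2$ is connected, and contains $(25,6)$ and almost all pairs of positive integers. Statement ($*$) in the proof of Theorem~\ref{thm:density} uses only (S1). Together with Ekedahl's sieve, it would give a modulus $M$, divisible by $24$, such that at least $90\%$ of the positive pairs $(a,b)\equiv(25,6)\bmod M$ are coprime and have an unobstructed fibre. But the sum of $\left(\frac ba\right)$ over the pairs $a,b\leq T$ in this class is $O(T^{3/2+\varepsilon})$, by \cite[Corollary~4]{HB}. So half of the coprime pairs are obstructed, a contradiction.

\subsection{Existence of a density}

Theorem~\ref{thm:density} leaves two questions open.

\begin{questions}
Let $\pi:Y\to\PP^n_\Q$ have rationally connected generic fibre and satisfy (S1).

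(i) If $\mathcal P$ is nonempty, does it have positive lower density, even when (S2) fails?

(ii) Does $\mathcal P$ always have a density?
\end{questions}

By Theorem~\ref{thm:main}, both questions concern finitely many classes on the generic fibre, and the remaining difficulties appear to be analytic. Substituting polynomials of large degree for $a$ and $b$ in~\eqref{eq:chatelet} leads to sums of Jacobi symbols over ranges which are very short compared with the moduli. To remove the reducedness hypothesis from Theorem~\ref{thm:density}~(b) by our method, one would need to know that the values of an irreducible polynomial are rarely divisible by the square of a large prime.

\end{document}
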